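\documentclass[12pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathrsfs,lmodern}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label={\rm (\roman*)}, leftmargin=*}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ind}{ind}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\sW}{\mathscr W}
\newcommand{\fh}{\mathfrak h}
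\newcommand{\fk}{\mathfrak k}

\begin{document}

\title[Lattice envelopes of arbitrary RAAGs]{Lattice envelopes of arbitrary right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite graph with at least two vertices. We prove that the right-angled Artin group $G(\Gamma)$ has a universal lattice envelope if and only if $\Out(G(\Gamma))$ is finite, and that the automorphism group of its Cayley graph is then universal. Caprace--De Medts had obtained the `if' part for star-rigid graphs. Without any assumption on $\Gamma$, we show that every totally disconnected lattice envelope of a finite index subgroup of $G(\Gamma)$ acts geometrically on a proper CAT(0) space. All these envelopes act geometrically on CAT(0) cube complexes if and only if no two vertices of $\Gamma$ have the same star. In particular, every group commensurable with a right-angled Artin group is CAT(0). Finally, when $\Gamma$ is irreducible and $\Out(G(\Gamma))$ is finite, we determine exactly when $G(\Gamma)$ has a virtually simple lattice envelope. This happens for the Petersen graph.
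\end{abstract}

\maketitle

\section{Introduction}

A \textbf{lattice envelope} of a countable group $\Lambda$ is a locally compact group $H$ in which $\Lambda$ is embedded as a lattice. The notion goes back to Furstenberg~\cite{Fur67}. For a large class of groups, Bader--Furman--Sauer~\cite{BFS} reduced the classification of envelopes to the case where $H$ is totally disconnected. This paper is concerned with that case for right-angled Artin groups.

Let $\Gamma$ be a finite simplicial graph with vertex set $S$. The \textbf{right-angled Artin group} (or \textbf{RAAG}) $G(\Gamma)$ is generated by $S$, subject to the relations that adjacent vertices commute. Adding the relations $s^2=1$ gives the right-angled Coxeter group $W(\Gamma)$. We denote by $X$ the Cayley graph of $G(\Gamma)$ with respect to $S$. For $s\in S$, let $s^\perp$ be the set of neighbours of $s$, and let $\st(s)=\{s\}\cup s^\perp$ be its \textbf{star}. We say that $t$ \textbf{dominates} $s$ if $s^\perp\subseteq\st(t)$. Distinct vertices with the same star are called \textbf{twins}. The graph $\Gamma$ is \textbf{irreducible} if its complement is connected.

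Caprace--De Medts~\cite{CDM} studied the envelopes of $G(\Gamma)$ under three conditions.
\begin{itemize}
\item[(R1)] No star disconnects $\Gamma$.
\item[(R2)] No vertex is dominated by another one.
\item[(R3)] No non-trivial automorphism of $\Gamma$ fixes a star pointwise.
\end{itemize}
Together, (R1) and (R2) are equivalent to the finiteness of $\Out(G(\Gamma))$, see \cite{Lau}. Condition (R3) is known as \textbf{star-rigidity}. Assuming all three, it is shown in \cite{CDM} that every envelope of $G(\Gamma)$ maps properly to a single group $\cU(\mathbf Y)\rtimes\Aut(\Gamma)$. Here $\cU(\mathbf Y)$ is the group of automorphisms of $X$ that preserve the labelling of the edges by $S$. It is also shown there that every compactly generated locally compact group quasi-isometric to $G(\Gamma)$ has a discrete quotient commensurable with $W(\Gamma)$, so that no envelope is virtually simple.

We have three goals: to find exactly which RAAGs have a largest envelope, to describe the envelopes when there is no largest one, and to see what becomes of the Coxeter quotient when (R3) fails.

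Call a lattice envelope $U$ of $G(\Gamma)$ \textbf{universal} if every lattice envelope $H$ admits a continuous proper homomorphism $H\to U$ that restricts to an automorphism of $G(\Gamma)$. This is the property established in \cite{CDM}. Our first result, proved in Section~\ref{sec:univ}, shows that (R3) is not needed for it, whereas (R1) and (R2) are necessary.

\begin{thmintro}\label{thm:universal}
Let $\Gamma$ be a finite graph with at least two vertices. The following are equivalent.
\begin{enumerate}
\item $\Out(G(\Gamma))$ is finite.
\item For every lattice envelope $H$ of $G(\Gamma)$, the inclusion $G(\Gamma)\to\Aut(X)$ extends to a continuous proper homomorphism $H\to\Aut(X)$.
\item $G(\Gamma)$ has a universal lattice envelope.
\end{enumerate}
\end{thmintro}

In general, one must therefore let the model space depend on the envelope. An action is called \textbf{geometric} if it is continuous, isometric, proper and cocompact. The following result, proved in Section~\ref{sec:CAT0}, holds for all graphs.

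\begin{thmintro}\label{thm:CAT0}
Let $\Gamma$ be any finite graph, let $\Lambda\leq G(\Gamma)$ be a subgroup of finite index, and let $H$ be a lattice envelope of $\Lambda$ with compact identity component.
\begin{enumerate}
\item $H$ acts geometrically on a proper CAT(0) space.
\item If $\Gamma$ has no twins, then $H$ acts geometrically on a locally finite CAT(0) cube complex, by cubical automorphisms.
\end{enumerate}
If $\Gamma$ has twins, then some discrete envelope of $G(\Gamma)$ does not act geometrically on any CAT(0) cube complex.
\end{thmintro}

Conversely, if $\Lambda$ acts geometrically on a proper CAT(0) space, then the isometry group of that space is an envelope of $\Lambda$. Thus, up to compact kernels, the totally disconnected envelopes of $\Lambda$ are exactly the closed totally disconnected overgroups of $\Lambda$ in such isometry groups.

The identity component is automatically compact if $\Gamma$ is connected and irreducible with at least two vertices \cite[Proposition~5.4]{CDM}, or if $G(\Gamma)$ is non-cyclic with finite outer automorphism group \cite[Theorem~10.1]{HH}. In those cases Theorem~\ref{thm:CAT0} applies to all envelopes. We do not classify the envelopes with non-compact identity component, for which the theorem can fail (Remark~\ref{rem:SL2}).

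When $\Out(G(\Gamma))$ is finite, assertion (ii) follows from the work of Huang--Kleiner~\cite{HK} and Horbez--Huang~\cite{HH}. For general graphs, even the case of discrete envelopes seems to be new.

\begin{corintro}\label{cor:comm}
Every group commensurable with $G(\Gamma)$ is CAT(0). All these groups are cocompactly cubulated if and only if $\Gamma$ has no twins.
\end{corintro}

Whether all virtually CAT(0) groups are CAT(0) is a long-standing question, see \cite{AHV}. Finite extensions of RAAGs were cubulated by Hensel--Kielak~\cite{HeK}, Bregman--Charney--Vogtmann~\cite{BCV} and Fioravanti~\cite{Fio}, under hypotheses ensuring that the finite group acts by \emph{untwisted} automorphisms. The closest result is \cite[Corollary~G]{Fio}, which cubulates a finite index overgroup provided it preserves the coarse median structure. Corollary~\ref{cor:comm} needs no such hypothesis.

To state the results on the third goal, we need some notation. For a finite graph $\Delta$, let $N(\Delta)$ be the normal subgroup of $\Aut(\Delta)$ generated by the pointwise stabilizers of the stars. Let $\overline\Delta$ be the graph whose vertices are the $N(\Delta)$-orbits, two distinct orbits being adjacent if they contain adjacent vertices. Set
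$$\cQ(\Delta)=W(\overline\Delta)\rtimes\big(\Aut(\Delta)/N(\Delta)\big).$$
Under (R3) we have $\cQ(\Gamma)=W(\Gamma)\rtimes\Aut(\Gamma)$. The \textbf{double} $\Gamma^\pm$ has two non-adjacent vertices $s^+,s^-$ for each $s\in S$, and $s^\varepsilon$ is adjacent to $t^\eta$ when $s$ is adjacent to $t$. The next three statements are proved in Section~\ref{sec:Aut}.

\begin{thmintro}\label{thm:structure}
Let $\Gamma$ be irreducible with at least two vertices. Then $\Aut(X)$ has a smallest non-trivial normal subgroup $\cM$, which is open and simple, and $\Aut(X)/\cM\cong\cQ(\Gamma^\pm)$. If (R2) holds, this quotient is isomorphic to $\cQ(\Gamma)$.
\end{thmintro}

The group $\cM$ is generated by the automorphisms that fix a halfspace pointwise. Simplicity theorems for such groups are due to Tits~\cite{Tits}, Haglund--Paulin~\cite{HP} and Lazarovich~\cite{Laz}, who also obtained virtual simplicity for certain highly symmetric links. Our contribution is the description of the quotient.

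\begin{thmintro}\label{thm:QI}
Let $\Gamma$ have at least two vertices and satisfy (R1) and (R2). Then every compactly generated locally compact group quasi-isometric to $G(\Gamma)$ has a continuous homomorphism to $\cQ(\Gamma)$ whose image is of finite index.
\end{thmintro}

\begin{corintro}\label{cor:simple}
Suppose in addition that $\Gamma$ is irreducible. The following are equivalent.
\begin{enumerate}
\item $G(\Gamma)$ has a virtually simple lattice envelope.
\item Some virtually simple, compactly generated locally compact group is quasi-isometric to $G(\Gamma)$.
\item The graph $\overline\Gamma$ is complete.
\end{enumerate}
\end{corintro}

Consider for example the Petersen graph, whose vertices are the $2$-subsets of $\{1,\dots,5\}$. It is irreducible and satisfies (R1) and (R2). The transposition $(1\,2)$ fixes the star of $\{1,2\}$ pointwise, so $N(\Gamma)=\Sym(5)$ and $\overline\Gamma$ is a point. Hence the universal envelope of $G(\Gamma)$ has a simple subgroup of index~$2$. So (R3) cannot be removed from the non-simplicity results of \cite{CDM}.

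Most of the paper is devoted to Theorem~\ref{thm:CAT0}. Huang's work on quasi-isometries \cite{Hua} tells us that certain parabolic subgroups are coarsely preserved by $H$, and a Baire category argument turns them into open subgroups. From these we build two families of walls. The first comes from relative ends, and the second from Euclidean coordinates obtained by averaging over $H$. The dual cube complex is cocompact if there are no twins. Otherwise we truncate it, an idea familiar from the relatively hyperbolic setting \cite{HW}.

\section{Preliminaries on RAAGs}

We write $G=G(\Gamma)$ and identify $G$ with the vertex set of $X$. Recall that $X$ is the $1$-skeleton of a CAT(0) cube complex. In any graph, $N_r(\Sigma)$ denotes the closed $r$-neighbourhood of a set of vertices $\Sigma$, and $\Sigma\approx\Sigma'$ means that $\Sigma$ and $\Sigma'$ are at finite Hausdorff distance. Stabilizers are denoted by subscripts.

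\subsection{Parabolic subgroups}

For $A\subseteq S$, let $G_A=\langle A\rangle$, and let $A^\perp$ be the set of vertices adjacent to all elements of $A$. The coset $gG_A$ is called a \textbf{standard coset} of \textbf{type} $A$. Its stabilizer $gG_Ag^{-1}$ is a \textbf{parabolic subgroup} of type $A$. We use the following standard facts, see \cite{AM} and \cite[\S2]{Hua}.
\begin{itemize}
\item[(P1)] Parabolic subgroups are closed under taking roots. Hence a subgroup lying in a bounded neighbourhood of a parabolic subgroup is contained in it. A chain of parabolic subgroups has at most $|S|+1$ distinct terms. The normalizer of $G_A$ is $G_A\times G_{A^\perp}$.
\item[(P2)] Standard cosets are convex. By the Helly property, for each $r$ there is $r'$ such that, given finitely many standard cosets pairwise at distance at most $r$, some vertex is within $r'$ of all of them.
\item[(P3)] The nearest point projection $\pi$ onto a standard coset commutes with the stabilizer of that coset. It maps an edge $(y,yt)$ either to a vertex, or to an edge $(x,xt)$ with $x^{-1}y\in G_{t^\perp}$.
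\end{itemize}

We call $A\subseteq S$ \textbf{saturated} if $t\in A$ and $\st(t)\subseteq\st(u)$ imply $u\in A$. Stars are saturated.

\begin{lem}\label{lem:shadow}
Let $\Sigma$ be a standard coset of saturated type with stabilizer $Q$, and let $V$ be a component of $X\setminus N_m(\Sigma)$. Then $Q_V$ is a parabolic subgroup of saturated type.
\end{lem}
\begin{proof}
After a translation, we may assume that $\Sigma=Q=G_A$ and $1\in\pi(V)$. Let $B$ be the set of labels of those edges of $V$ that are not collapsed by $\pi$. Let $(y,yt)$ be such an edge, with image $(x,xt)$. The element $xtx^{-1}=yty^{-1}$ of $Q$ maps $y$ to $yt$, so it stabilizes $V$. It also maps $x$ to $xt$. Since $V$ is connected, $Q_V$ is therefore transitive on $\pi(V)$, that is, $\pi(V)=Q_V$. In particular $x,xt\in Q_V$, so $G_B\leq Q_V$. By connectedness we also have $\pi(V)\subseteq G_B$. Thus $Q_V=G_B$.

Suppose that $\st(t)\subseteq\st(u)$. Then $u\in A$ and $u$ commutes with $x^{-1}y$, so $yuy^{-1}=xux^{-1}\in Q$. Hence $yu$ is a neighbour of $y$ at the same distance from $\Sigma$. It follows that $yu\in V$ and $\pi(yu)=xu$, so $u\in B$.
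\end{proof}

\subsection{Stable subsets}

A subset of $X$ is \textbf{stable} if every quasi-isometry $X\to X$ maps it within finite Hausdorff distance of a standard coset. We call $A\subseteq S$ \textbf{closed} if it contains every vertex that dominates one of its elements. Closed sets are saturated. The following results are proved in \cite[\S3]{Hua} for arbitrary finite graphs.

\begin{thm}[Huang]\label{thm:Huang}
\leavevmode
\begin{enumerate}
\item For each $s\in S$, either $s$ belongs to a clique $A$ such that $G_A$ is stable, or $G_{s^\perp}$ is stable.
\item If $A$ is a closed clique, then $G_A$ is stable.
\end{enumerate}
\end{thm}

Note that \emph{the type of a stable standard coset is closed}. Indeed, suppose that $t\notin A$ dominates $s\in A$. The automorphism $s\mapsto st$ maps $G_A$ to a subgroup whose image in $\mathbf Q^S$ does not span a coordinate subspace. That subgroup is therefore not commensurable with a parabolic one.

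A vertex $s$ is \textbf{flat} if all vertices dominating it lie in $\st(s)$, and \textbf{branching} otherwise. A branching vertex lies in no closed clique, so $G_{s^\perp}$ is stable. If $s$ is flat, then
$$D_s=\{t\in S\mid\st(s)\subseteq\st(t)\}$$
is the smallest closed clique containing $s$, and it consists of flat vertices. We set
$$A_s=\st(s)\ \text{ if $s$ is flat},\qquad A_s=s^\perp\ \text{ if $s$ is branching}.$$
For flat $s$, the definitions give
\begin{equation}\label{eq:Ds}
D_s=\bigcap_{t\in\st(s)}A_t.
\end{equation}

Let $\cZ$ be the set of conjugates of the free abelian groups $G_{D_s}$, with $s$ flat. Given $Z=gG_{D_s}g^{-1}$, the group $P_Z=gG_{\st(s)}g^{-1}$ is both the centralizer and the normalizer of $Z$, and $Z$ is its centre. Let $Z^-<Z$ be the parabolic subgroup obtained by removing $s$ and its twins from $D_s$. By the above, $\cZ$ consists exactly of those stable abelian parabolic subgroups $Z$ that have a unique maximal proper stable parabolic subgroup, and that subgroup is $Z^-$. We set
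$$E_Z=(Z/Z^-)\otimes\RR,$$
and write $[z]\in E_Z$ for the class of $z\in Z$. If $\Gamma$ has no twins, then every $E_Z$ is a line.

\section{Open subgroups of totally disconnected envelopes}\label{sec:open}

In this section and the next, $\Lambda\leq G$ has finite index and $H$ is a totally disconnected lattice envelope of $\Lambda$.

\subsection{Rigid sets}

Let $K\leq H$ be a compact open subgroup. Being torsion-free, $\Lambda$ acts freely on $H/K$. As it has finite covolume, it has finitely many orbits there, so it is cocompact. Embed $G$ equivariantly in a disjoint union of $[G:\Lambda]$ copies of $H/K$, and add the $H$-translates of the edges of $X$ and of finitely many further edges. This gives a connected locally finite graph $\Omega$ on which $H$ acts geometrically, and which contains $X$ as a $\Lambda$-invariant subgraph.

Let $o=1\in X$, and fix a $\Lambda$-equivariant retraction $q\colon\Omega\to X$ on vertices. It moves vertices by a bounded amount, and the maps $q\circ h$, for $h\in H$, restrict to uniform quasi-isometries of $X$.

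If $L\leq H$ is open, then $\Lambda$ has finitely many orbits on $H/L$, and $\Lambda\cap L$ is cocompact in $L$. In particular $Lo\approx\Lambda\cap L$. Two open subgroups $L,L'$ with $Lo\approx L'o$ are commensurable.

A non-empty set $R\subseteq\Omega$ is called \textbf{rigid} if
\begin{itemize}
\item $H_R$ is open and has finitely many orbits on $R$;
\item each translate $hR$ is at finite Hausdorff distance from a standard coset of saturated type.
\end{itemize}
We choose such a coset $\Sigma(R)\approx R$, and denote its stabilizer by $Q(R)$. By (P1), the group $Q(R)$ does not depend on the choice and contains $\Lambda_R$ with finite index. We may thus choose the cosets $\Lambda$-equivariantly. The translates of $R$ fall into finitely many $\Lambda$-orbits, so the Hausdorff distance between $hR$ and $\Sigma(hR)$ is bounded independently of $h$. Moreover, each vertex lies in finitely many translates of $R$. If $L$ is open and $Lo$ is at finite Hausdorff distance from a stable set, then $Lo$ is rigid.

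\begin{lem}\label{lem:Baire}
If the $H$-translates of a non-empty set $\Sigma\subseteq\Omega$ fall into countably many $\approx$-classes, then the subgroup $\{h\in H\mid h\Sigma\approx\Sigma\}$ is open.
\end{lem}
\begin{proof}
Let $\Sigma_i$ be representatives of these classes. The set of $h$ such that $h\Sigma$ and $\Sigma_i$ are at Hausdorff distance at most $n$ is closed, and lies in one coset of the subgroup. These countably many sets cover $H$, so one of them has non-empty interior.
\end{proof}

If $Q$ is a stable parabolic subgroup and $h\in H$, there is a unique parabolic subgroup ${}^hQ$ with $hQ\approx{}^hQ$, and it is again stable. This action of $H$ extends the conjugation action of $\Lambda$. It preserves inclusions by (P1), and it preserves the abelian parabolic subgroups because they are those of polynomial growth. Therefore $H$ acts on $\cZ$, and ${}^h(Z^-)=({}^hZ)^-$. By Lemma~\ref{lem:Baire}, the stabilizer $H_Z$ is open. We have $\Lambda_Z=\Lambda\cap P_Z$.

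\begin{lem}\label{lem:open}
Let $Q$ be a parabolic subgroup of type $A_s$ for some $s\in S$, or let $Q\in\cZ$. Then there is an open subgroup $L_Q\leq H$ with $\Lambda\cap L_Q=\Lambda\cap Q$, and $L_Qo$ is rigid.
\end{lem}
\begin{proof}
If $s$ is flat, then $Q=P_Z$ for some $Z\in\cZ$, and we take $L_Q=H_Z$. Its orbit is rigid because $hH_Zo\approx P_{{}^hZ}$.

Suppose that $s$ is branching, and set $A=s^\perp$ and $B=A^\perp$. We treat $Q=G_A$; for a conjugate, translate all subsets of $X$ below accordingly. The vertex $s$ is isolated in $B$, and $B$ contains some $t\neq s$. The group $M=\{h\mid hG_A\approx G_A\}$ is open by Lemma~\ref{lem:Baire}, and $Mo\approx\Pi:=G_A\times G_B$ by (P1).

The edge $(1,s)$ disconnects the Cayley graph of $G_B$. Let $\fh_B$ be the side containing $s$, and let $\fh=G_A\times\fh_B$. An element $m\in M$ induces a quasi-isometry of $\Pi$ that coarsely preserves $G_A$. Every path in $\Pi$ leaving $\fh$ passes through $G_A$. So for large $r$, a quasi-inverse of $m$ maps each component of $\Pi\setminus N_r(G_A)$ either into $\fh$ or into its complement. Hence $m\fh$ is at finite Hausdorff distance from the union of $\Pi\cap N_r(G_A)$ and some of these components. There are finitely many components for each $r$, and $H/M$ is countable. Thus Lemma~\ref{lem:Baire} applies to $\fh$, and
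$$L_Q=\{m\in M\mid m\fh\approx\fh\}$$
is open. Clearly $G_A$ preserves $\fh$. If $1\neq b\in G_B$, then the symmetric difference of $\fh_B$ and $b\fh_B$ is a non-empty union of cosets of $\langle t\rangle$. Such a coset goes arbitrarily far from the two cut edges, so $b\fh_B\not\approx\fh_B$. Therefore $\Lambda\cap L_Q=\Lambda\cap G_A$. The orbit $L_Qo$ is rigid since $G_A$ is stable.

For $Q\in\cZ$, we intersect finitely many of the above subgroups, using \eqref{eq:Ds}. The orbit is rigid since $Q$ is stable.
\end{proof}

\subsection{Relative ends}

For $U\subseteq\Omega$, let $\partial U$ be the set of endpoints of the edges joining $U$ to its complement. Components of the complement of a neighbourhood of a rigid set need not have rigid boundary. The next lemma shows that enough of them do.

\begin{lem}\label{lem:ends}
Let $R$ be rigid and let $r_0\geq0$. There is an $H_R$-invariant family $\mathscr U$ of subsets of $\Omega$, consisting of finitely many orbits, with the following properties.
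\begin{enumerate}
\item Each $U\in\mathscr U$ is a component of $\Omega\setminus N_r(R)$ for some $r\geq r_0$. Its stabilizer is open and has finitely many orbits on $\partial U$.
\item $\partial U$ is rigid for each $U\in\mathscr U$.
\item Every vertex far enough from $R$ belongs to some member of $\mathscr U$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $H_R$ has finitely many orbits of edges in $N_{r+1}(R)$. Hence it has finitely many orbits of components $U$ of $\Omega\setminus N_r(R)$. For each of them, $H_R\cap H_U$ is open and has finitely many orbits on $\partial U$, so that $\partial U\approx\Lambda_R\cap H_U$.

Let $n=2|S|+3$. Choose successively large numbers $m_0,r_1,m_1,\dots,m_{n-1},r_n$, so that the following holds for every translate $R'$ of $R$. If $U_{i+1}$ is a component of $\Omega\setminus N_{r_{i+1}}(R')$, and $U_i$ is the component of $\Omega\setminus N_{r_i}(R')$ containing it, then $q(U_{i+1})$ lies in a single component $V_i$ of $X\setminus N_{m_i}(\Sigma(R'))$, and $V_i\subseteq U_i$. This is possible since $q$ has bounded displacement and $R'$ is uniformly close to $\Sigma(R')$. With $\Lambda'=\Lambda_{R'}$, we obtain
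\begin{equation}\label{eq:sandwich}
\Lambda'_{U_{i+1}}\leq\Lambda'_{V_i}\leq\Lambda'_{U_i}.
\end{equation}
By Lemma~\ref{lem:shadow}, the middle group has finite index in the parabolic subgroup $Q(R')_{V_i}$, which is of saturated type.

For $i<n$, call $U_i$ \textbf{good} if it contains some $U_{i+1}$ with $\partial U_{i+1}\approx\partial U_i$. This notion is $H$-invariant. If $U_i$ is good, then the three groups in \eqref{eq:sandwich} are commensurable, so $\partial U_i\approx Q(R')_{V_i}$. Thus the family $\mathscr U$ of good components for $R$ satisfies (i) and (ii).

A vertex outside $N_{r_n}(R)$ lies in components $U_0\supseteq\dots\supseteq U_n$. By \eqref{eq:sandwich} and (P1), the $n$ parabolic subgroups $Q(R)_{V_i}$ decrease, so three consecutive ones coincide, say those with indices $i-1,i,i+1$. Then \eqref{eq:sandwich} gives $\Lambda'_{U_{i+1}}=\Lambda'_{U_i}$, so $U_i$ is good. This proves (iii).
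\end{proof}

\subsection{Euclidean coordinates}

The group $\Lambda$ has finitely many orbits on $\cZ$. We set $R_Z=H_Zo$ for one $Z$ in each $H$-orbit, and $R_{{}^hZ}=hR_Z$. These sets are rigid, and $Q(R_Z)=P_Z$.

\begin{prop}\label{prop:coord}
There are Euclidean metrics on the spaces $E_Z$, an action of $H$ on their disjoint union by isometries $E_Z\to E_{{}^hZ}$, and maps $f_Z\colon\Omega\to E_Z$ with $f_{{}^hZ}(hx)=hf_Z(x)$, such that the following hold.
\begin{enumerate}
\item $H_Z$ acts on $E_Z$ as a crystallographic group, with open kernel. The group $\Lambda_Z$ acts by translations, and $z\in\Lambda\cap Z$ translates by $[z]$.
\item The maps $f_Z$ are uniformly Lipschitz, and $f_Z$ is constant on every edge outside a uniformly bounded neighbourhood of $R_Z$.
\item For each rigid set $R$, the diameter of $f_Z(hR)$ is uniformly bounded over all $h\in H$ and $Z\in\cZ$ with $Z\not\leq Q(hR)$.
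\end{enumerate}
\end{prop}
\begin{proof}
\emph{Linear parts.} The group $L_Z$ from Lemma~\ref{lem:open} is compactly generated, totally disconnected and of polynomial growth. By \cite[Theorem~2]{Los}, it has a compact open normal subgroup $K_Z$. Let $h\in H$ and $Z'={}^hZ$. The open subgroups $hL_Zh^{-1}$ and $L_{Z'}$ are commensurable, and $(\Lambda\cap Z')K_{Z'}$ has finite index in $L_{Z'}$. So for $z$ in a finite index subgroup of $\Lambda\cap Z$, there is a unique $h_*(z)\in\Lambda\cap Z'$ with $hzh^{-1}\in h_*(z)K_{Z'}$. This defines a linear map $h_*\colon Z\otimes\mathbf Q\to Z'\otimes\mathbf Q$. It is characterized by
\begin{equation}\label{eq:linear}
\sup_{n\in\ZZ}\,d\big(hz^no,\ h_*(z)^no\big)<\infty .
\end{equation}
It follows that $(hh')_*=h_*h'_*$, and that $h_*$ induces a map $E_Z\to E_{Z'}$. The linear action of $H_Z$ on $E_Z$ is trivial on $\Lambda_Z$ and on $K_Z$, so it has finite image. We may thus choose an $H$-invariant family of inner products on the spaces $E_Z$.

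\emph{A $\Lambda_Z$-equivariant coordinate.} Fix an orbit representative $Z=gG_{D_s}g^{-1}$. Define $F\colon X\to E_Z$ by $F(1)=0$ and, for $t\in S$,
$$F(yt)-F(y)=\begin{cases}[yty^{-1}]&\text{if }yty^{-1}\in Z,\\ 0&\text{otherwise.}\end{cases}$$
This is consistent, since opposite edges of a square give the same element $yty^{-1}$. For $p\in P_Z$ we have $F(py)=F(p)+F(y)$, and $F(z)=[z]$ for $z\in Z$.

If $F$ is not constant on the edge $(y,yt)$, then $\st(t)=\st(s)$ and $y\in gG_{\st(s)}$, so $Z=yG_{D_t}y^{-1}$. Consequently, \emph{$F$ is constant on every standard coset of saturated type that is not stabilized by $Z$}. We extend $F$ to $\Omega$ by precomposing it with $q$.

\emph{Averaging.} Using the invariant probability measure on $\Lambda_Z\backslash H_Z$, set
$$f_Z(x)=\int_{\Lambda_Z\backslash H_Z}h_*^{-1}\big(F(hx)-F(ho)\big)\,dh .$$
The integrand is well defined and locally constant in $h$. By invariance of the measure,
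$$f_Z(hx)=h_*f_Z(x)+f_Z(ho)\qquad(h\in H_Z).$$
So $\xi\mapsto h_*\xi+f_Z(ho)$ is an isometric action of $H_Z$ for which $f_Z$ is equivariant. Its kernel contains $K_Z\cap H_o$, and $\Lambda_Z$ acts by translations. For $z\in\Lambda\cap Z$, the translation vector is $\lim f_Z(z^no)/n$. This equals $[z]$ by \eqref{eq:linear} and bounded convergence.

Each compact open subgroup of $H_Z$ acts freely on $\Lambda_Z\backslash H_Z$, with finitely many orbits of equal measure. Hence compact open sets have rational measure, and $f_Z$ takes rational values. The image of the finitely generated group $\Lambda_Z$ is therefore a lattice of translations. It has finite index in the image of $H_Z$. This proves (i) for $Z$.

Property (ii) holds for $F$, and passes to the average because $H_Z$ preserves $R_Z$. For (iii), let $R'$ be a translate of $R$ with $Z\not\leq Q(R')$. This says that $Z$ lies in no bounded neighbourhood of $R'$, so $Z\not\leq Q(hR')$ for all $h\in H_Z$. Thus $F$ is constant on $\Sigma(hR')$, and $F(hR')$ has uniformly bounded diameter. The same then holds for $f_Z(R')$.

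Finally, set $f_{{}^hZ}=h_*\circ f_Z\circ h^{-1}$ for $h$ in a transversal of $H/H_Z$, and extend the action equivariantly. The linear part of each $h$ is $h_*$. All the assertions carry over, the last part of (i) by \eqref{eq:linear}.
\end{proof}

\begin{lem}\label{lem:triangular}
\leavevmode
\begin{enumerate}
\item If $Z,Z'\in\cZ$ commute and $Z\not\leq Z'$, then $\Lambda\cap Z'$ acts trivially on $E_Z$.
\item Let $Z_1,\dots,Z_k\in\cZ$ be distinct and pairwise commuting, let $\xi_i\in E_{Z_i}$, and let $x\in\Omega$. There is $\lambda\in\Lambda\cap\langle Z_1,\dots,Z_k\rangle$ such that each $f_{Z_i}(\lambda x)$ is at uniformly bounded distance from $\xi_i$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), the group $\Lambda\cap Z'\leq\Lambda_Z$ acts by translations. Its orbits are bounded by Proposition~\ref{prop:coord}(iii), applied to $L_{Z'}o$.

For (ii), order the groups so that $Z_i\not\leq Z_j$ when $i<j$. Adjust the $j$-th coordinate by an element of $\Lambda\cap Z_j$, successively for $j=1,\dots,k$. By (i), no step affects the earlier coordinates.
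\end{proof}

\section{Actions of envelopes on CAT(0) spaces}\label{sec:CAT0}

\subsection{The walls}

A \textbf{wall} is a partition $\omega$ of $\Omega$ into two non-empty \textbf{sides}. Its boundary $\partial\omega$ is the boundary of either side. Two walls \textbf{cross} if each side of one meets each side of the other. We define an $H$-invariant family $\sW$ of walls of two kinds. Each wall comes with a rigid set $R(\omega)$, called its \textbf{support}.

\emph{End walls.} The standard cosets whose type is some $A_s$ fall into finitely many $\Lambda$-orbits. For each representative $\Sigma$, Lemma~\ref{lem:open} gives a rigid set $R\approx\Sigma$. Choose $r_0$ so large that $q$ maps each component of $\Omega\setminus N_{r_0}(R)$ into a single component of $X\setminus N_1(\Sigma)$, and let $\mathscr U$ be given by Lemma~\ref{lem:ends}. The end walls are the $H$-translates of the walls $\{U,\Omega\setminus U\}$ with $U\in\mathscr U$. Their support is $R(\omega)=\partial\omega$.

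\emph{$Z$-walls.} For one $Z$ in each $H$-orbit of $\cZ$, choose a basis of the translation lattice of $H_Z$ in $E_Z$. Choose a translate of each coordinate hyperplane that avoids the countable set $f_Z(\Omega)$, and take all $H$-translates of these hyperplanes. In each $E_Z$ we obtain a locally finite family of affine hyperplanes. They have a finite set $J_Z$ of directions, and those of a given direction form a periodic sequence. Pulling them back by $f_Z$ gives the $Z$-walls. Their support is $R(\omega)=R_Z$.

If a wall arises in several ways, we choose one of them to define its support. The walls and the supports fall into finitely many $H$-orbits. In this section, all bounds are uniform in the walls, vertices, cubes and elements of $\cZ$ under consideration.

\begin{lem}\label{lem:walls}
\leavevmode
\begin{enumerate}
\item Each wall $\omega$ has an open stabilizer, and $\partial\omega$ lies in a bounded neighbourhood of $R(\omega)$. Each vertex lies in the boundary of a bounded number of walls.
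\item There is $\kappa$ such that if $d(\partial\omega,\partial\omega')>\kappa$, then $\partial\omega'$ lies in one side of $\omega$, and the other side of $\omega$ is contained in a side of $\omega'$. In particular $\omega$ and $\omega'$ do not cross.
\item $Z$-walls of different directions cross. If $\omega$ is not a $Z$-wall and $Z\leq Q(R(\omega))$, then $\omega$ crosses every $Z$-wall.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For end walls this follows from Lemma~\ref{lem:ends}(i). For $Z$-walls it follows from Proposition~\ref{prop:coord}(i) and (ii). Indeed, a vertex $x$ of $\partial\omega$ is close to $R_Z$, and $f_Z(x)$ is close to the hyperplane defining $\omega$.

(ii) We claim that, for some $\kappa$, any two points of $\partial\omega$ are joined by a chain in $\partial\omega$ with steps of length at most $\kappa$. For an end wall this holds because $\partial\omega$ is rigid. For a $Z$-wall, let $\Lambda_0\leq\Lambda_Z$ be the stabilizer of a defining hyperplane. It has finitely many orbits on $\partial\omega$, since $\Lambda_Z$ has finitely many orbits on pairs consisting of a vertex $x$ near $R_Z$ and a hyperplane near $f_Z(x)$. Moreover, $\Lambda_0$ is the kernel of a homomorphism $\Lambda_Z\to\ZZ$ that is non-trivial on the centre. Hence $\Lambda_0$ is a direct factor of a finite index subgroup of $\Lambda_Z$, so it is finitely generated. The claim follows.

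If $d(\partial\omega,\partial\omega')>\kappa$, the claim shows that $\partial\omega'$ lies in one side $U$ of $\omega$, and that $\partial\omega$ lies in one side $U'$ of $\omega'$. No edge leaves the set $\Omega\setminus(U\cup U')$, so this set is empty.

(iii) The first assertion holds because $f_Z(\Omega)$ is cobounded in $E_Z$. Let $Z\leq Q(R(\omega))$. If $\omega$ is an end wall, then a finite index subgroup of $Z$ preserves both sides of $\omega$, so each side has cobounded image in $E_Z$. If $\omega$ is a $Z'$-wall with $Z'\neq Z$, then $Z$ and $Z'$ commute, and we apply Lemma~\ref{lem:triangular}(ii).
\end{proof}

\subsection{The dual cube complex}

By Lemma~\ref{lem:walls}(i), any two vertices of $\Omega$ are separated by finitely many walls. Let $\cC$ be the CAT(0) cube complex dual to $\sW$, see \cite{Sag,Nica}. A vertex of $\cC$ selects one side of each wall, so that any two selected sides meet and all but finitely many of them contain $o$. Hyperplanes of $\cC$ correspond to walls, and they cross exactly when the walls do. There is an equivariant map $\Omega\to\cC$, and the vertex stabilizers of $H$ on $\cC$ are open.

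\begin{lem}\label{lem:Helly}
Given finitely many pairwise crossing walls $\omega_i$, there is a vertex of $X$ at bounded distance from all the cosets $\Sigma(R(\omega_i))$. Moreover, $\cC$ is finite-dimensional.
\end{lem}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:walls}(i), (ii) and (P2). A ball of bounded radius meets the supports of boundedly many end walls, and it meets $R_Z$ for boundedly many $Z$. At most $|J_Z|$ of the $\omega_i$ are $Z$-walls. So the number of walls $\omega_i$ is bounded.
\end{proof}

\begin{lem}\label{lem:free}
No non-trivial element of $\Lambda$ stabilizes a cube of $\cC$.
\end{lem}
\begin{proof}
Let $1\neq\lambda\in\Lambda$. It suffices to show that $\lambda$ has an unbounded orbit on $\cC$. Write $\lambda=g\lambda_0g^{-1}$ with $\lambda_0$ cyclically reduced, and let $T\subseteq S$ be the set of letters of $\lambda_0$. Then $\lambda$ translates a geodesic line $\gamma$ of $X$ whose set of edge labels is $T$.

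Suppose first that $T\not\subseteq A_s$ for some $s\in T$. Let $(x,xs)$ be an edge of $\gamma$, and let $\Sigma=xG_{A_s}$. Each half of $\gamma$ crosses infinitely many hyperplanes of $X$ labelled by $T\setminus A_s$, and these do not meet $\Sigma$. So both halves eventually leave every neighbourhood of $\Sigma$. They do so in different components of $X\setminus N_1(\Sigma)$, because all edges parallel to $(x,xs)$ lie in $N_1(\Sigma)$. By Lemma~\ref{lem:ends}(iii) and the choice of $r_0$, some end wall has a side $U$ such that $\lambda^nx\in U$ and $\lambda^{-n}x\notin U$ for all large $n$. The sets $\lambda^kU$ are then pairwise distinct. For some $k_0$, they separate $x$ from $\lambda^nx$ whenever $k_0\leq k\leq n-k_0$. So the orbit of $x$ in $\cC$ is unbounded.

Otherwise $T$ is a clique of flat vertices. A power of $\lambda$ is then a product of non-trivial elements $z_t\in\Lambda\cap g\langle t\rangle g^{-1}$, with $t\in T$. Choose $s\in T$ with minimal star, and let $Z=gG_{D_s}g^{-1}$. If $\st(t)\neq\st(s)$, then $s\notin D_t$, so $z_t$ acts trivially on $E_Z$ by Lemma~\ref{lem:triangular}(i). The product of the remaining $z_t$ lies in $Z\setminus Z^-$, so it is a non-trivial translation of $E_Z$. Hence an orbit of $\lambda$ crosses infinitely many $Z$-walls.
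\end{proof}

\subsection{Truncation}

The $Z$-walls of a given direction form a chain ordered like $\ZZ$, whose dual cube complex is a line. Collapsing all other hyperplanes gives a cubical map from $\cC$ to that line. Together these maps form an equivariant family
$$c_Z\colon\cC\to\RR^{J_Z}.$$
Since $f_Z(\Omega)$ is cobounded, the distances $|c_Z(x)-c_Z(x')|$ and $|f_Z(x)-f_Z(x')|$ are comparable for $x,x'\in\Omega$, up to multiplicative and additive constants. The group $\Lambda\cap Z$ acts on $\RR^{J_Z}$ by translations, and coboundedly on $c_Z(\Omega)$. Hence the closed convex hull $C_Z$ of $c_Z(\Omega)$ lies in a bounded neighbourhood of $c_Z(\Omega)$. For $y\in\cC$, set
$$\delta_Z(y)=d(c_Z(y),C_Z).$$

\begin{lem}\label{lem:convex}
There is $\rho$ such that $\max(\delta_Z,\rho)$ is a convex function on $\cC$ for every $Z\in\cZ$.
\end{lem}
\begin{proof}
Let $y$ be a vertex of $\cC$, and let $\omega$ be a wall dual to an edge at $y$. Suppose that $\omega$ is not a $Z$-wall and does not cross all $Z$-walls. We claim that $\delta_Z(y)$ is bounded.

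By Lemma~\ref{lem:walls}(iii) we have $Z\not\leq Q(R(\omega))$. So $f_Z(\partial\omega)$ has bounded diameter, by Proposition~\ref{prop:coord}(iii). Pick $x\in\partial\omega$, and let $\omega'$ be a $Z$-wall defined by a hyperplane far from $f_Z(x)$. Then $\partial\omega'$ is far from $\partial\omega$. By Lemma~\ref{lem:walls}(ii), the side of $\omega'$ not containing $x$ is disjoint from a side of $\omega$. Now $y$ and its neighbour across $\omega$ select the same side of $\omega'$, which must therefore meet both sides of $\omega$. So they select the side containing $x$. Thus $y$ and $x$ are separated by boundedly many $Z$-walls, and the claim follows.

Let $\rho_1$ be the resulting bound, and let $y$ be a vertex with $\delta_Z(y)>\rho_1$. Every wall adjacent to $y$ is then a $Z$-wall or crosses all $Z$-walls. In each direction, the two $Z$-walls between which $y$ lies are adjacent to $y$. Indeed, otherwise one of them would be separated from $y$ by a wall adjacent to $y$ that does not cross it. It follows that the union of the cubes containing $y$ is a product $[-1,1]^{J_Z}\times\cC'$, on which $c_Z$ is the first projection up to a translation.

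Consequently, wherever $\delta_Z>\rho_1+|J_Z|$, the map $c_Z$ sends geodesics locally to affine paths, so $\delta_Z$ is locally convex. If $\rho>\rho_1+|J_Z|$ for all $Z$, then $\max(\delta_Z,\rho)$ is locally convex along every geodesic, hence convex.
\end{proof}

We now define
$$Y=\{y\in\cC\mid\delta_Z(y)\leq\rho\text{ for all }Z\in\cZ\}.$$
This is a closed convex $H$-invariant subset of $\cC$. It contains the image of $\Omega$.

\begin{lem}\label{lem:cocompact}
$\Lambda$ has finitely many orbits of maximal cubes of $\cC$ meeting $Y$.
\end{lem}
\begin{proof}
Let $\sigma$ be such a cube. Being maximal, it is determined by the set $\sW_\sigma$ of walls crossing it. Let $x$ be a vertex given by Lemma~\ref{lem:Helly} for $\sW_\sigma$. Let $\cZ_\sigma$ be the set of $Z$ such that $\sW_\sigma$ contains a $Z$-wall with support $R_Z$. We shall move $x$ to a vertex $x'$ that is still close to all the supports, and such that $f_Z(x')$ is close to the hyperplanes defining these $Z$-walls, for every $Z\in\cZ_\sigma$.

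Since $\sigma$ meets $Y$, the set $c_Z(\sigma)$ is at bounded distance from $c_Z(x_Z)$ for some $x_Z\in\Omega$. Hence $\xi_Z=f_Z(x_Z)$ is at bounded distance from every hyperplane defining a $Z$-wall of $\sW_\sigma$.

Let $\cZ'$ consist of those $Z\in\cZ_\sigma$ that are contained in $Q(R(\omega))$ for all $\omega\in\sW_\sigma$. These groups commute pairwise. By Lemma~\ref{lem:triangular}(ii), there is $\lambda\in\Lambda$ in the group they generate such that $f_Z(\lambda x)$ is at bounded distance from $\xi_Z$ for all $Z\in\cZ'$. Set $x'=\lambda x$. Since $\lambda$ stabilizes each coset $\Sigma(R(\omega))$ with $\omega\in\sW_\sigma$, the vertex $x'$ is at bounded distance from all the supports.

Let $Z\in\cZ_\sigma\setminus\cZ'$, and let $\omega\in\sW_\sigma$ be a $Z$-wall with support $R_Z$. There is $\omega'\in\sW_\sigma$ with $Z\not\leq Q(R(\omega'))$. Then $f_Z(R(\omega'))$ has bounded diameter, and $\omega'\neq\omega$. As $\omega$ crosses $\omega'$, the set $\partial\omega$ comes within bounded distance of $R(\omega')$. So does $x'$. Hence $f_Z(x')$ is at bounded distance from the hyperplanes defining $\omega$.

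Thus $x'$ has the required properties. Given $x'$, they leave only finitely many possibilities for the walls of $\sW_\sigma$. Since $\Lambda$ has finitely many orbits on $X$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CAT0}]
The torsion-free group $\Lambda$ embeds as a lattice in $H/H^\circ$, so we may assume that $H$ is totally disconnected. The space $Y$ is complete and CAT(0). By Lemmas~\ref{lem:free} and~\ref{lem:cocompact}, the maximal cubes meeting $Y$ form a locally finite complex on which $\Lambda$ acts freely and cocompactly. Hence $Y$ is proper, and $\Lambda$ acts geometrically on it. The action of $H$ is continuous since point stabilizers are open. It is geometric since $\Lambda$ is cocompact in $H$. This proves (i).

If $\Gamma$ has no twins, then $|J_Z|=1$ and $C_Z=\RR$ for all $Z$. Thus $Y=\cC$, which proves (ii).

Finally, let $s,t$ be twins. The automorphism $\tau$ given by $s\mapsto t$ and $t\mapsto s^{-1}t$, and fixing the other generators, has order~$6$. Suppose that $G\rtimes\langle\tau\rangle$ acts geometrically on a CAT(0) cube complex. Let $A$ be a maximal clique containing $s$ and $t$. No finite index subgroup of $G_A$ lies in an abelian subgroup of higher rank. By the cubical flat torus theorem \cite[Theorem~3.6]{WW}, the crystallographic group $G_A\rtimes\langle\tau\rangle$ therefore acts geometrically on a convex subcomplex. By \cite{Hag}, its point group is then conjugate in $\mathrm{GL}_{|A|}(\RR)$ to a group of signed permutation matrices.

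The characteristic polynomial of a signed permutation matrix is a product of factors $x^m\pm1$. That of $\tau$ is $(x^2-x+1)(x-1)^{|A|-2}$. As $x^m\pm1$ has simple roots, one factor would have to be $x^2-x+1$ or $(x^2-x+1)(x-1)$, which is absurd.
\end{proof}

Corollary~\ref{cor:comm} is the special case where $H$ is discrete.

\begin{remark}\label{rem:SL2}
The hypothesis on the identity component cannot be dropped. The RAAG $F_2\times\ZZ$ is a lattice in the universal cover of $\mathrm{SL}_2(\RR)$. If that Lie group acted geometrically on a proper CAT(0) space, a generator of its centre would be a hyperbolic isometry. The translation action on its axes would give a non-zero homomorphism to $\RR$, contradicting perfectness.
\end{remark}

\section{The universal envelope}\label{sec:univ}

\subsection{Existence}

A bijection of $G$ is \textbf{flat-preserving} if it permutes the standard cosets whose type is a clique. We use the vertex rigidity theorem of Bestvina--Kleiner--Sageev and Huang, in the form given in \cite[Theorem~1.3]{HK}.

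\begin{thm}\label{thm:vertex}
Suppose that $\Out(G)$ is finite and $G\not\cong\ZZ$. Each quasi-isometry of $X$ is at finite distance from a unique flat-preserving bijection. The distance is bounded in terms of the quasi-isometry constants.
\end{thm}

The next lemma plays the role of \cite[Lemma~5.1]{CDM}.

\begin{lem}\label{lem:Z}
Let $L\leq\Sym(\ZZ)$ be a uniformly bi-Lipschitz group containing the translations. Then the subgroup $L^+$ preserving both ends of $\ZZ$ consists of the translations.
\end{lem}
\begin{proof}
Let $I_n=\{m\in\ZZ\mid m\leq n\}$. For $g\in L^+$, the symmetric difference of $g(I_n)$ and $I_{g(n)}$ has uniformly bounded size. The integer
$$\ind(g)=|g(I_n)\setminus I_n|-|I_n\setminus g(I_n)|$$
does not depend on $n$. It defines a homomorphism $L^+\to\ZZ$, and it differs from $g(n)-n$ by a uniformly bounded amount. Hence the kernel of $\ind$ has finite orbits. These form a translation-invariant partition of $\ZZ$, so they are singletons. Thus $\ind$ is injective. As it maps the translations onto $\ZZ$, the lemma follows.
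\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}, (i)$\Rightarrow$(ii)$\Rightarrow$(iii)]
The identity component of $H$ is compact by \cite[Theorem~10.1]{HH}; see also \cite[Proposition~5.4 and Remark~5.5]{CDM}. We may thus assume that $H$ is totally disconnected, and use the notation of Section~\ref{sec:open} with $\Lambda=G$.

For $h\in H$, let $\alpha(h)$ be the flat-preserving bijection at finite distance from $q\circ h$. By uniqueness, $\alpha$ is a homomorphism that extends the action of $G$ by left multiplication. Moreover $d(\alpha(h)x,hx)$ is uniformly bounded, so the maps $\alpha(h)$ are uniformly bi-Lipschitz. They permute the \textbf{standard lines} $g\langle s\rangle$.

Let $\ell$ be a standard line. By Lemma~\ref{lem:Z}, the end-preserving permutations of $\ell$ induced by $H$ are exactly its translations. Therefore, if $\alpha(h)$ maps $\ell$ to $\ell'$, it conjugates the translation group of $\ell$ onto that of $\ell'$. Such a bijection is an isometry. Every edge of $X$ lies in a standard line, so $\alpha(H)\leq\Aut(X)$.

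The map $\alpha$ sends compact sets to relatively compact sets. Suppose that $h_i\to h$ and $\alpha(h_i)\to a$. Then $d(ax,hx)$ is bounded independently of $x\in X$, and we get $a=\alpha(h)$ by the uniqueness in Theorem~\ref{thm:vertex}. (Here $a$ is flat-preserving: along a flat, the maps $\alpha(h_i)$ eventually agree at one point and its neighbours, hence everywhere.) So the graph of $\alpha$ is closed, and $\alpha$ is continuous. It is proper because $H$ acts properly on $\Omega$. This proves (ii). Since $G$ is a lattice in $\Aut(X)$, assertion (iii) follows.
\end{proof}

\subsection{Non-existence}

Discrete envelopes are enough to rule out a universal one.

\begin{proof}[Proof of Theorem~\ref{thm:universal}, (iii)$\Rightarrow$(i)]
Let $U$ be a universal envelope, and let $\mathcal A\leq\Aut(G)$ be the image of the normalizer of $G$ in $U$. That normalizer is closed and contains $G$ as a normal lattice. So the quotient by $G$ is compact, and it maps continuously to the discrete group $\Out(G)$. Hence $\mathcal A$ contains the inner automorphisms with finite index.

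Applying universality to $G\rtimes F$, we see that every finite subgroup $F\leq\Aut(G)$ is conjugate into $\mathcal A$. After replacing $\mathcal A$ by a conjugate, we may assume that it contains the group $I\cong(\ZZ/2\ZZ)^S$ generated by the inversions $s\mapsto s^{-1}$.

The image of $\mathcal A$ in $\mathrm{GL}(\ZZ^S)$ is finite, so it preserves a positive definite form. This form is diagonal because it is $I$-invariant. The vectors $\pm e_s$ are the only non-zero lattice vectors that are not a sum of two non-zero lattice vectors with non-negative inner product. Hence $\mathcal A$ acts by signed permutation matrices. The underlying permutations lie in $\Aut(\Gamma)$, since the kernel of the commutator map $\bigwedge^2\ZZ^S\to[G,G]/[G,[G,G]]$ is spanned by the $e_s\wedge e_t$ with $s,t$ adjacent.

Assume that $\Out(G)$ is infinite. We find an automorphism $\tau$ of finite order that is not conjugate into $\mathcal A$. Generators that are not mentioned are fixed by $\tau$.

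\emph{Case 1: two distinct vertices $s,t$ dominate each other.} Let $\tau(s)=t$ and $\tau(t)=s^{-1}t^{-1}$. Then $\tau$ has order~$3$, and its coinvariants in $\ZZ^S$ contain $\ZZ/3\ZZ$. The coinvariants of a signed permutation matrix have no odd torsion.

\emph{Case 2: Case 1 does not occur, but some $t$ dominates some $s\neq t$.} Let $\tau(s)=st$ and $\tau(t)=t^{-1}$. This is an involution whose matrix $m$ is such that $m-1$ has rank one and is non-zero modulo~$2$. A signed permutation matrix with these properties is a signed transposition. A transposition in $\Aut(\Gamma)$ exchanges two vertices that dominate each other, and there are none.

\emph{Case 3: (R2) holds and (R1) fails.} By \cite{Lau}, we have $\Aut(G)=\mathcal G\rtimes\Aut(\Gamma)$, where $\mathcal G$ consists of the automorphisms $\varphi$ of the form $\varphi(c)=w_c\,c^{\varepsilon_c(\varphi)}w_c^{-1}$ for all $c\in S$, with $\varepsilon_c(\varphi)=\pm1$. For $s\in S$ and $c,c'\notin\st(s)$, let $d_{s,c,c'}(\varphi)$ be the exponent sum of $s$ in $w_cw_{c'}^{-1}$. This is well defined, because the centralizers of $c$ and $c'$ do not involve $s$. It vanishes on $I$ and on inner automorphisms, and
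$$d_{s,c,c'}(\varphi\varphi')=d_{s,c,c'}(\varphi)+\varepsilon_s(\varphi)\,d_{s,c,c'}(\varphi').$$
Hence the $\varphi\in\mathcal G$ for which all $d_{s,c,c'}(\varphi)$ are even form a normal subgroup $\mathcal G_0$ of $\Aut(G)$. An element of $\mathcal A\cap\mathcal G$ is a product $\varphi\iota$ with $\iota\in I$ and all $\varepsilon_s(\varphi)=1$. A power of $\varphi$ is inner, so all $d_{s,c,c'}(\varphi)$ vanish. Thus $\mathcal A\cap\mathcal G\leq\mathcal G_0$.

Now choose $s$ such that $\Gamma\setminus\st(s)$ is disconnected, and let $C$ be one of its components. Let $\tau(s)=s^{-1}$, and $\tau(c)=scs^{-1}$ for $c\in C$. This is an involution in $\mathcal G\setminus\mathcal G_0$. So none of its conjugates lies in $\mathcal A$.
\end{proof}

\section{Discrete quotients and simplicity}\label{sec:Aut}

\subsection{A Coxeter quotient without star-rigidity}

The following is a variant of the implosion construction of \cite[Proposition~4.4]{CDM}, in which the automorphisms need not permute the types globally. We refer to \cite{CDM} for the terminology on buildings.

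\begin{lem}\label{lem:implosion}
Let $H$ act on the chamber graph of a right-angled building $\mathcal B$ of type $\Delta$. Suppose that each panel is partitioned into two non-empty classes, in a way that is $H$-invariant and compatible with parallelism of panels. Then there are a homomorphism $\Phi\colon H\to\cQ(\Delta)$ and a surjective, $1$-Lipschitz, $\Phi$-equivariant map $p\colon\mathcal B\to W(\overline\Delta)$.
\end{lem}
\begin{proof}
Fix a chamber $c_0$ and set $p(c_0)=1$. For $s$-adjacent chambers $c,d$, require that $p(d)=p(c)$ if they are in the same class, and that $p(d)=p(c)\bar s$ otherwise. Here $\bar s$ is the image of $s$ in $\overline\Delta$. This rule is consistent on each spherical residue of rank at most~$2$. It therefore defines a map $p$, which is surjective and $1$-Lipschitz.

An element $h\in H$ induces at each chamber $c$ a permutation $\sigma(h,c)\in\Aut(\Delta)$ of the types of panels. If $c,d$ are $s$-adjacent, then $\sigma(h,c)$ and $\sigma(h,d)$ agree on $\st(s)$; see the proof of \cite[Proposition~2.1]{CDM}. So the class $\bar\sigma(h)$ of $\sigma(h,c)$ modulo $N(\Delta)$ does not depend on $c$. Induction along galleries gives
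$$p(hc)=p(hc_0)\cdot\bar\sigma(h)(p(c)).$$
We set $\Phi(h)=(p(hc_0),\bar\sigma(h))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QI}]
Let $H$ be such a group, and let $\mathcal B$ be the building of $G(\Gamma)$. We use the theorem of Huang--Kleiner \cite{HK} in the form of \cite[Theorem~4.2 and Proposition~4.5]{CDM}, which does not assume (R3). It gives a continuous cobounded action of $H$ on the chamber graph of $\mathcal B$. It also gives surjections from the panels to $\ZZ$ that are compatible with parallelism and $H$-equivariant up to isometries of $\ZZ$. Partition each panel by parity and apply Lemma~\ref{lem:implosion}. The kernel of $\Phi$ contains the stabilizer of finitely many chambers, so it is open. The group $\Phi(H)$ acts coboundedly on $W(\overline\Gamma)$, so it has finite index in $\cQ(\Gamma)$.
\end{proof}

\subsection{The automorphism group of the Cayley graph}

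Let $\Gamma$ be irreducible with at least two vertices, and let $\Delta=\Gamma^\pm$, which is also irreducible. Following Davis--Januszkiewicz~\cite{DJ}, we identify $X$ with the Cayley graph of $W(\Delta)$, that is, with the chamber graph of the thin building of type $\Delta$. Lemma~\ref{lem:implosion} gives a homomorphism $\Phi\colon\Aut(X)\to\cQ(\Delta)$ with open kernel. It is surjective, since it restricts to the natural quotient map on $W(\Delta)\rtimes\Aut(\Delta)$.

For a halfspace $\fh$ of $X$, let $\cM_\fh$ be the group of automorphisms that fix its complement pointwise. Let $\cM$ be the normal subgroup generated by all the $\cM_\fh$. We make three observations.
\begin{itemize}
\item[(a)] An automorphism that fixes the carrier $W_{\st(a)}$ of a hyperplane pointwise belongs to $\cM$. Indeed, it is the product of its restrictions to the two halfspaces, each extended by the identity.
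\item[(b)] Let $\sigma_x\in\Aut(\Delta)$, for $x\in X$, be such that $\sigma_x$ and $\sigma_{xa}$ always agree on $\st(a)$. Then there is a unique automorphism $h$ fixing $1$ with $\sigma(h,x)=\sigma_x$ for all $x$. It is defined along paths, using the simple connectedness of the square complex on $X$.
\item[(c)] For each edge $(x,xa)$, there is a halfspace $\fh(x,a)$ not containing $x$ such that every geodesic from $x$ to a vertex of $\fh(x,a)$ starts with that edge. To see this, take a walk $a=b_1,\dots,b_m$ in the complement of $\Delta$ that visits all vertices. Let $\fh(x,a)$ contain $xb_1\cdots b_m$ but not $xb_1\cdots b_{m-1}$. For $y\in\fh(x,a)$, the element $x^{-1}y$ has a reduced word beginning with $b_1\cdots b_m$. No letter other than $b_1$ can be moved to the front of that word.
\end{itemize}

\begin{prop}\label{prop:kernel}
We have $\ker\Phi=\cM$.
\end{prop}
\begin{proof}
An element of $\cM_\fh$ fixes some vertex and all but at most one of its neighbours, hence all of them. So $\cM\leq\ker\Phi$.

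Let $h$ fix $1$ and its neighbours. Choose vertices $a$ and $b\notin\st(a)$ of $\Delta$, and let $\pi$ be the projection onto $W_{\st(a)}$. By (b), there is an automorphism $h'$ fixing $1$ with $\sigma(h',x)=\sigma(h,\pi(x))$ for all $x$. It agrees with $h$ on $W_{\st(a)}$, so $h'^{-1}h\in\cM$ by (a). By (c), the map $\pi$ is constantly equal to $1$ along geodesics from $1$ to $\fh(1,b)$. So $h'$ fixes that halfspace pointwise. Thus $h\in\cM$.

By (a) we also have $N(\Delta)\leq\cM$. So $\cM$ contains the stabilizer of $1$ in $\ker\Phi$. Being normal, $\cM$ contains the elements $a\,\nu(a)=a\nu a\nu^{-1}$ for $\nu\in N(\Delta)$, and hence the kernel of $W(\Delta)\to W(\overline\Delta)$. That kernel is transitive on $p^{-1}(1)$, which contains the orbit of $1$ under $\ker\Phi$. Therefore $\ker\Phi\leq\cM$.
\end{proof}

\begin{lem}\label{lem:displace}
Every non-trivial $g\in\Aut(X)$ maps some halfspace into its complement.
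\end{lem}
\begin{proof}
Let $gx\neq x$. The labels of the first edges of the geodesics between two given vertices form a clique. The graph $\Delta$ is not a union of two cliques, since $\Gamma$ is not complete. So there is an edge $(x,xa)$ that does not start a geodesic from $x$ to $gx$, and whose image under $g$ does not start a geodesic from $gx$ to $x$. Let $\fh=\fh(x,a)$. For $y\in\fh$, the median of $x,y,gx$ is $x$. Hence $\fh$ lies on the same side as $x$ of any hyperplane separating $x$ from $gx$. Likewise $g\fh$ lies on the same side as $gx$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $T\neq1$ be a subgroup of $\Aut(X)$ normalized by $\cM$. We show that $\cM\leq T$, using the commutator arguments of Tits~\cite{Tits}. This proves both that $\cM$ is simple and that it is the smallest non-trivial normal subgroup.

Let $\cU^+$ be the subgroup of $\cU(\mathbf Y)$ generated by its vertex stabilizers. It is simple by \cite[Theorem~3.9]{CDM}. The exchange of $s^+$ and $s^-$ fixes the star of $r^+$ for any $r\notin\st(s)$, so it lies in $N(\Delta)$. Hence $\cU^+\leq\cM$ by Proposition~\ref{prop:kernel}. Restricting a conjugate of such an exchange to one side of a hyperplane shows that $\cU^+\cap\cM_\fk\neq1$ for every halfspace $\fk$. Together with Lemma~\ref{lem:displace}, this implies that all the groups $\cU^+\cap\cM_\fk$ are non-abelian.

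Choose $t\in T$ and a halfspace $\fh$ with $t\fh\cap\fh=\varnothing$. For $u,u'\in\cM_\fh$, we have $[u,u']=[[u,t],u']\in T$, where $[u,t]=utu^{-1}t^{-1}$. Thus $T\cap\cU^+\neq1$, and so $\cU^+\leq T$. In particular, $T$ contains all $G$-conjugates of $r^2$ for $r\in S$, since each is a product of two inversions centred at adjacent vertices.

Let $\fk$ be any halfspace, and let $(x,xs^{\pm1})$ be an edge entering it, where $x\in G$ and $s\in S$. Choose $r\notin\st(s)$, and let $g=xr^2x^{-1}\in T$. The halfspace $g^n\fk$ projects to the single point $xr^{2n}$ of the line $x\langle r\rangle$. So these halfspaces, for $n\geq0$, are pairwise disjoint and all avoid a common halfspace. For $u\in\cM_\fk$, the product $\tilde u=\prod_{n\geq0}g^nug^{-n}$ therefore converges to an element of $\cM$, and $u=[\tilde u,g]\in T$. Hence $\cM\leq T$.

By Proposition~\ref{prop:kernel}, the group $\cM$ is open and $\Aut(X)/\cM\cong\cQ(\Gamma^\pm)$. If (R2) holds, then the pairs $\{s^+,s^-\}$ are exactly the classes of vertices of $\Gamma^\pm$ with the same neighbours. Hence $\Aut(\Gamma^\pm)=I\rtimes\Aut(\Gamma)$ and $N(\Gamma^\pm)=I\rtimes N(\Gamma)$, so that $\cQ(\Gamma^\pm)\cong\cQ(\Gamma)$.
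\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
If $\overline\Gamma$ is complete, then $\cQ(\Gamma)$ is finite, and $\Aut(X)$ is virtually simple by Theorem~\ref{thm:structure}. So (iii) implies (i). Every envelope is cocompact by Theorem~\ref{thm:universal}, so (i) implies (ii). If $\overline\Gamma$ is not complete, then $\cQ(\Gamma)$ is infinite and residually finite. By Theorem~\ref{thm:QI}, every compactly generated locally compact group quasi-isometric to $G(\Gamma)$ then has arbitrarily large finite quotients, and is not virtually simple. So (ii) implies (iii).
\end{proof}

\end{document}
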